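\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\PP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\fra}{\mathfrak a}
\newcommand{\frb}{\mathfrak b}
\newcommand{\frc}{\mathfrak c}
\newcommand{\frm}{\mathfrak m}
\newcommand{\frn}{\mathfrak n}
\newcommand{\frq}{\mathfrak q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\QM}{QM}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{thmA}{Theorem A}
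\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\numberwithin{equation}{section}

\begin{document}

\title[Seshadri constants of valuations]{Seshadri constants of valuations computing asymptotic jumping numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a real valuation $v$ on a regular excellent scheme over $\QQ$ we attach a Seshadri constant, which is positive exactly when $v$ is quasi-monomial. If $v$ computes an asymptotic jumping number $\lct^\frq(\fra_\bullet)$, we prove that this constant is at least $1/(A(v)+v(\frq))$. We also prove a converse, and both estimates are optimal in every dimension. This sharp quantitative form of the Jonsson--Musta\c{t}\u{a} conjecture gives an explicit finite set of ideals on whose log resolutions $v$ is monomial.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

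Let $X$ be a separated, regular, connected, excellent scheme over $\QQ$. The jumping number of a graded sequence of ideals $\fra_\bullet$ on $X$ with respect to a nonzero ideal $\frq$ is
\[
\lct^\frq(\fra_\bullet)=\inf_v\frac{A(v)+v(\frq)}{v(\fra_\bullet)}.
\]
Here $v$ runs over the nontrivial real valuations with center on $X$, and $A$ is the log discrepancy. Suppose that this number is finite. Jonsson and Musta\c{t}\u{a} showed that some $v$ \emph{computes} it, in the sense that $v$ attains the infimum \cite[Theorems A and 7.3]{JM}. They conjectured that every such $v$ is quasi-monomial, and proved this for surfaces, following \cite{FJ}. For $\frq=\cO_X$, Xu \cite{Xu} proved that at least one such $v$ is quasi-monomial. The full conjecture was recently established by Bao, Guan, Mi, Sun, Yuan and Zhou \cite{BGMSYZ}, using Skoda's division theorem and strong openness. Conversely, every quasi-monomial valuation computes some jumping number \cite{JM2}.

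These statements are qualitative. Let $\xi$ be the center of $v$, let $k$ be the residue field at $\xi$, and put $n=\dim\cO_{X,\xi}$. Consider the graded ring
\[
G=G^v=\bigoplus_{t\geq0}\{f\in\cO_{X,\xi}\mid v(f)\geq t\}/\{f\in\cO_{X,\xi}\mid v(f)>t\}
\]
and its field of fractions $L_v$. Then $v$ is quasi-monomial if and only if $\trdeg_kL_v=n$. This gives no information on the degrees in which $n$ independent elements of $G$ appear, and $G$ need not be finitely generated. Our purpose is to show that these degrees are governed by the jumping number alone.

Let $G_{\leq t}\subseteq L_v$ be the sum of the graded pieces of degree at most $t$, a finite-dimensional vector space over $k$. We say that a subspace $V\subseteq L_v$ \emph{separates $s$-jets} if the map
\[
L_v\otimes_kV\longrightarrow(L_v\otimes_kL_v)/I^{s+1}
\]
has rank $\binom{n+s}{n}$, where $I$ is the ideal of the diagonal. For $s\geq1$ this forces $v$ to be quasi-monomial, and it then means that $V$ separates $s$-jets at a general point of a variety with function field $L_v$. In analogy with \cite{Dem}, we define the \emph{Seshadri constant} of $v$ by
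\[
\eps(v):=\sup\{s/t\mid t>0\text{ and $G_{\leq t}$ separates $s$-jets}\}.
\]
Thus $\eps(v)>0$ if and only if $v$ is quasi-monomial. We also put
\[
\lambda(v):=\inf\{A(v)+v(\frq)\mid v\text{ computes some finite }\lct^\frq(\fra_\bullet)\text{ on }\Spec\cO_{X,\xi}\},
\]
with $\inf\emptyset=\infty$. The results of \cite{BGMSYZ} and \cite{JM2} say that $\lambda(v)$ is finite if and only if $1/\eps(v)$ is finite. Our main result is the optimal comparison of the two numbers.

\begin{thmA}
For every nontrivial real valuation $v$ whose center on $X$ has codimension $n$,
\[
\frac1{\eps(v)}\leq\lambda(v)\leq\frac n{\eps(v)}.
\]
If $v$ computes a finite jumping number $\lct^\frq(\fra_\bullet)$ on $X$, then
\[
\eps(v)\geq\frac1{A(v)+v(\frq)}.
\]
For every $n$, the constants $1$ and $n$ are best possible.
\end{thmA}

The asymptotic invariant $\eps(v)$ in turn controls $G$ in explicit degrees.

\begin{thmB}
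If $v$ is a nontrivial quasi-monomial valuation, then $G_{\leq t}$ separates $s$-jets for $t\geq(n+s)/\eps(v)-A(v)$, and it generates the field $L_v$ for $t\geq2n/\eps(v)-A(v)$.
\end{thmB}

Together, the theorems give an effective version of the conjecture in \cite{JM}.

\begin{corC}
Let $v$ be any valuation computing $\lambda=\lct^\frq(\fra_\bullet)<\infty$, normalized by $v(\fra_\bullet)=1$.
\begin{enumerate}
\item[(i)] There are $f_1,\dots,f_n\in\cO_{X,\xi}$ with $v(f_i)\leq(n+1)\lambda-A(v)$ whose initial forms in $G$ are algebraically independent over $k$.
\item[(ii)] The field $L_v$ is generated by elements of $G$ of degree at most $2n\lambda-A(v)$.
\item[(iii)] We have $v\in\QM(Y,D)$ for every log-smooth pair $(Y,D)$ over $X$ that gives a log resolution of the finitely many ideals $\{v\geq t\}$ with $t\leq(n+1)\lambda-A(v)$.
\end{enumerate}
\end{corC}

For the log canonical threshold, the bound in (i) and (iii) is $nA(v)$. We do not know whether the degrees in Corollary~C are optimal. Our methods require characteristic zero.

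The proof does not use \cite{Xu} or \cite{BGMSYZ}. We explain it for a divisorial valuation $v$ on $k[x_1,\dots,x_n]$. The main point is that the inequality expressing that $v$ computes a jumping number survives when the log discrepancy of a valuation is replaced by that of its restriction to $k[x_1,\dots,x_j]$. We deduce this from the Restriction Theorem and Viehweg's fiber product trick \cite{Vie}; the argument is an algebraic counterpart of Berndtsson's theorem on the variation of Bergman kernels \cite{Ber}. For each $j$ we then choose a key polynomial $p_j$, in the spirit of MacLane \cite{Mac}. The $j$th inequality bounds from below the degree of a curve on which the initial forms of $p_1,\dots,p_{j-1}$ are constant and that of $p_j$ is not. Every curve through a general point is of this kind for some $j$. To reach arbitrary valuations, we take a limit over an ultrapower of $k$, as was done for log canonical thresholds in \cite{dFM}.

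Section~\ref{S1} contains the reduction to affine space and a description of the log discrepancy by Jacobians and Wronskians. The inequality for restrictions is proved in \S\ref{S2}. We treat divisorial valuations in \S\ref{S3} and the general case in \S\ref{S4}. The examples in \S\ref{S5} show that Theorem~A is sharp.

\section{Preliminaries}\label{S1}

We follow the notation of \cite{JM}. In particular, a divisorial valuation is a positive multiple of some $\ord_E$, and $r_{Y,D}$ is the retraction onto $\QM(Y,D)$. A valuation \emph{on} a ring is understood to be nonnegative on that ring.

\subsection{Initial forms}
Let $w$ be a real valuation of a field $K$, trivial on a subfield $k$. We write $L_w$ for the field of fractions of its associated graded ring, and $\bar f\in L_w$ for the initial form of $f\in K^*$. The number $\trdeg_kL_w$ is the sum of the rational rank of $w$ and the transcendence degree of its residue field over $k$. The criterion for quasi-monomiality in the introduction is therefore \cite[Proposition 3.7]{JM}. For $k\subseteq K'\subseteq K$ we have Abhyankar's inequality
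\begin{equation}\label{abh}
\trdeg(L_w/L_{w|K'})\leq\trdeg(K/K').
\end{equation}
It implies that a divisorial valuation of a function field restricts to a divisorial or trivial valuation on every such subfield.

\subsection{Multiplier ideals}
We use the following facts about a graded sequence $\frc_\bullet$ on a smooth variety $Y$ in characteristic zero, or on a localization of one.
\begin{enumerate}
\item[(M1)] For a nonzero function $h$, we have $\lct^{(h)}(\frc_\bullet)\geq\mu$ if and only if $h\in\cJ(\frc_\bullet^{\mu'})$ for all $\mu'<\mu$. This holds if and only if $A(w)+w(h)\geq\mu\,w(\frc_\bullet)$ for all divisorial $w$, or equivalently for all $w$ \cite[Proposition 2.12, Corollaries 2.16 and 6.9]{JM}.
\item[(M2)] If $w$ is nontrivial and $A(w)<\infty$, then
\[
\mu\,w(\frc_\bullet)-A(w)<w(\cJ(\frc_\bullet^\mu))\leq\mu\,w(\frc_\bullet)
\]
\cite[Propositions 6.2 and 6.5, Remark 6.3]{JM}.
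\item[(M3)] If $Y'\to Y$ is a dominant morphism of smooth varieties, then $\cJ((\frc_\bullet\cO_{Y'})^\mu)\subseteq\cJ(\frc_\bullet^\mu)\cO_{Y'}$. This is a form of the Restriction Theorem \cite[Example 9.5.8]{Laz}.
\end{enumerate}
We also use the Kawamata--Viehweg vanishing theorem, in its absolute and relative forms \cite[\S9.1]{Laz}.

\subsection{Reduction to affine space}\label{reduction}
Let $\fra_\bullet(v)$ be the sequence of valuation ideals of $v$, and put $\varphi_v(w):=w(\fra_\bullet(v))$. By \cite[Lemma 2.4]{JM}, this is the largest $c$ such that $w\geq cv$. If $A(v)=\infty$, then $\eps(v)=0$ and $\lambda(v)=\infty$, so we assume that $A(v)<\infty$.

Given a nonzero $q\in\cO_{X,\xi}$, we call $v$ \emph{$q$-minimal} if
\begin{equation}\label{minimal}
A(w)+w(q)\geq(A(v)+v(q))\,\varphi_v(w)
\end{equation}
for all $w$ with center $\xi$. By \cite[Theorem 7.8]{JM}, $\lambda(v)$ is the infimum of $A(v)+v(q)$ over all such $q$. The same theorem shows that if $v$ computes $\lct^\frq(\fra_\bullet)<\infty$ on $X$, then $v$ is $q$-minimal for every $q\in\frq_\xi$ with $v(q)=v(\frq)$. Hence $\lambda(v)\leq A(v)+v(\frq)$, and the second assertion of Theorem~A follows from the first.

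By Cohen's theorem, $\cO_{X,\xi}$ has the same completion as $R=k[x_1,\dots,x_n]$ at the origin. Extension and restriction identify the valuations of finite log discrepancy centered at these two points, and preserve $A$ \cite[Corollary 5.11, Proposition 5.13]{JM}. They preserve $G^v$ and $\varphi_v$ as well, since valuation ideals contain powers of the maximal ideal $\frm$. Moreover, \eqref{minimal} depends only on $q$ modulo $\frm^d$ when $d\,v(\frm)>A(v)+v(q)$, because $w(\frm^d)\geq d\,v(\frm)\varphi_v(w)$.

We may therefore assume from now on that $X=\Spec R$ and that $v$ is centered at the origin. Then \eqref{minimal} holds trivially for the valuations on $R$ with other centers, as these have $\varphi_v(w)=0$. Note that $v$ takes only finitely many values on $R$ below any given bound. It will be useful to allow in \eqref{minimal} a \emph{formal root} $q=q_0^{1/b}$, where $q_0\in R$ is nonzero, $b$ is a positive integer, and $w(q):=w(q_0)/b$.

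\subsection{Jacobians and Wronskians}
Let $K=k(x_1,\dots,x_n)$. For $g=(g_1,\dots,g_n)$ in $K^*$, put
\[
A_g(w):=\sum_iw(g_i)-w(\Jac(g)),\qquad\text{where }\Jac(g)=\det(\partial g_i/\partial x_l).
\]
For $s\geq1$ and a family $f=(f_i)$ of $\binom{n+s}{n}$ elements of $K^*$, put $W_s(f):=\det(\partial^\alpha f_i)_{|\alpha|\leq s,\,i}$. The first two parts of the next lemma are well known; compare \cite{Tem}.

\begin{lemma}\label{jac}
Let $w$ be a valuation on $R$, trivial on $k$.
\begin{enumerate}
\item[(i)] We have $A(w)=\sup_gA_g(w)$.
\item[(ii)] We have $A(w)=A_g(w)$ if and only if $\bar g_1,\dots,\bar g_n$ are algebraically independent over $k$.
\item[(iii)] With $\kappa=\binom{n+s}{n+1}$, we have $\kappa A(w)\geq\sum_iw(f_i)-w(W_s(f))$. Equality holds if and only if the span of the $\bar f_i$ separates $s$-jets.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(Y,D)$ be a log-smooth pair and $\eta$ the center of $w$ on $Y$. Choose $y_1,\dots,y_n\in\cO_{Y,\eta}$ whose differentials form a basis of $\Omega_{Y/k,\eta}$, such that $y_1,\dots,y_r$ define the components of $D$ through $\eta$ and the other $y_i$ are units. Then
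\[
A_y(w)=w(D+K_{Y/X})=A(r_{Y,D}(w)).
\]
This gives the inequality ``$\leq$'' in (i).

Suppose that $w\in\QM(Y,D)$. The derivations $\delta_l=y_l\,\partial/\partial y_l$ preserve the ideals of $\cO_{Y,\eta}$ generated by monomials in $y_1,\dots,y_r$. Thus $w(\delta_lh)\geq w(h)$ for all $h\in K$, and we get induced derivations $\bar\delta_l=\bar y_l\,\partial/\partial\bar y_l$ of $L_w$. These form a basis of the $k$-derivations of $L_w$. The element $\theta=\Jac(y)/(y_1\cdots y_n)$ has value $-A(w)$, and
\[
\Jac(g)=\theta\det(\delta_lg_i),\qquad W_s(f)=\theta^\kappa\det(\delta^\alpha f_i).
\]
The second formula holds because the matrix expressing the $\partial^\alpha$ in terms of the $\delta^\alpha$ is block triangular, with diagonal blocks the symmetric powers of a matrix of determinant $\theta$. Now $w(\det(\delta_lg_i))\geq\sum w(g_i)$, with equality if and only if $\det(\bar\delta_l\bar g_i)\neq0$. Similarly, $w(\det(\delta^\alpha f_i))\geq\sum w(f_i)$, with equality if and only if $\det(\bar\delta^\alpha\bar f_i)\neq0$. This proves the lemma for quasi-monomial $w$.

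In general, choose $(Y,D)$ resolving the numerators and denominators of the finitely many nonzero functions involved. Then $w_0=r_{Y,D}(w)$ agrees with $w$ on these functions, and $A(w_0)\leq A(w)$, with equality only if $w=w_0$ \cite[Corollaries 4.8 and 5.4]{JM}. The inequalities for $w$ follow, and equality in (ii) or (iii) forces $w$ to be quasi-monomial. The conditions on initial forms in (ii) and (iii) also force this, so we are back in the previous case.
\end{proof}

Taking $g_n=x_n$ in (i), we obtain
\begin{equation}\label{onevar}
A(w)\geq A(w|_{k[x_1,\dots,x_{n-1}]})+w(x_n).
\end{equation}

\section{Log discrepancies of restrictions}\label{S2}

In this section and the next, $v$ is a divisorial valuation centered at the origin, with value group $\ZZ$.

\subsection{Adding a variable}
Let $S=R[z]$, and extend $v$ to $S$ by
\[
\nu\Bigl(\sum f_iz^i\Bigr):=\min_i\,(v(f_i)+i).
\]
The graded ring of $\nu$ is $G[z]$. Setting $z=1$ identifies its piece of degree $m$ with $G_{\leq m}$, and the residue field of $\nu$ with $L:=L_v$. In particular $\nu$ is divisorial, and $A(\nu)=A(v)+1$ by Lemma~\ref{jac}(ii). For nonzero $f\in S$ we denote by $\bar f\in G_{\leq\nu(f)}$ the residue of $f/z^{\nu(f)}$. On $R$ this agrees with the earlier notation.

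Put $\frn_m=\{f\in S\mid\nu(f)\geq m\}$ and $\varphi=\varphi_\nu$. For $0\leq j\leq n$, let $S_j=k[z,x_1,\dots,x_j]$, and for a valuation $w$ on $S$ let
\[
a_j(w):=A(w|_{S_j})-w(z).
\]
By \eqref{onevar}, we have $0=a_0(w)\leq a_1(w)\leq\dots\leq a_n(w)$, and all these inequalities are strict for $w=\nu$.

\begin{proposition}\label{projection}
Suppose that $v$ is $q$-minimal for a formal root $q=q_0^{1/b}$. For $1\leq j\leq n$, put $\lambda_j=a_j(\nu)+v(q)$. Then every divisorial valuation $w$ on $S$ satisfies
\[
a_j(w)+w(q)\geq\lambda_j\,\varphi(w).
\]
\end{proposition}

Note that $0<\lambda_j\leq\lambda_n=A(v)+v(q)$. The case $j=n$ follows from \eqref{minimal}, since $a_n(w)\geq A(w|_R)$ by \eqref{onevar}, and $\varphi(w)\leq\varphi_v(w|_R)$.

\subsection{Fiber powers}
Fix $j$ with $1\leq j<n$, and write
\[
y=(x_{j+1},\dots,x_n),\qquad A'(w)=A(w)-A(w|_{S_j}),\qquad\rho=A'(\nu).
\]
For $N\geq1$, let $S^{(N)}=S_j[y^{(1)},\dots,y^{(N)}]$ be the $N$th tensor power of $S$ over $S_j$. Let $\iota_i\colon S\to S^{(N)}$ be the inclusions of the factors, and $\Delta\colon S^{(N)}\to S$ the multiplication map.

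\begin{lemma}\label{diagonal}
There is a divisorial valuation $\tilde\nu$ on $S^{(N)}$ such that $\tilde\nu\circ\iota_i=\nu$ for all $i$,
\[
\tilde\nu\leq\nu\circ\Delta,\qquad\text{and}\qquad A(\tilde\nu)=A(\nu|_{S_j})+N\rho.
\]
\end{lemma}

\begin{proof}
Both $\nu$ and $\nu|_{S_j}$ are divisorial, with uniformizer $z$. Choose birational morphisms $U\to\Spec S$ and $U_j\to\Spec S_j$ from smooth varieties on which $z$ defines smooth prime divisors $E$ and $E_j$ corresponding to these valuations. By generic smoothness of $E\dashrightarrow E_j$, we may shrink $U$ around the generic point of $E$ to get a smooth morphism $U\to U_j$.

Let $U^{(N)}$ be the $N$th fiber power of $U$ over $U_j$. It is smooth, and it is irreducible because the generic fiber of $U\to U_j$ is birational to an affine space. It maps birationally to $\Spec S^{(N)}$. The divisor of $z$ on $U^{(N)}$ is smooth. Let $\tilde E$ be its component containing the diagonal copy of $E$, and put $\tilde\nu=\ord_{\tilde E}$.

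The projections $U^{(N)}\to U$ are smooth, so $\tilde\nu\circ\iota_i=\nu$. For nonzero $f\in S^{(N)}$, the function $f/z^{\tilde\nu(f)}$ is regular near $\tilde E$, and restricting it to the diagonal gives $\nu(\Delta f)\geq\tilde\nu(f)$. Finally, the Jacobian of $U^{(N)}\to\Spec S^{(N)}$ is the product of the Jacobian of $U_j\to\Spec S_j$ and of the $N$ relative Jacobians of the factors. Each of the latter has order $\rho$ along $\tilde E$.
\end{proof}

Now fix a divisorial valuation $w_0$ on $S$ with $w_0(z)>0$. Let $\cW$ be the set of divisorial valuations on $S$ that agree with $w_0$ on $S_j$.

\begin{lemma}\label{viehweg}
Let $g\in S$ be nonzero, and let $a\geq0$ and $\mu>0$. If
\[
A'(w)+w(g)+a\geq\mu\,\varphi(w)\qquad\text{for all }w\in\cW,
\]
then $w(g)+a\geq(\mu-\rho)\varphi(w)$ for all $w\in\cW$.
\end{lemma}

\begin{proof}
Fix $w\in\cW$, with valuation ring $\cO$ and uniformizer $\pi$. After rescaling $\cW$ and $a$, we may assume that $w(\pi)=1$. Consider
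\[
T=\cO[y^{(1)},\dots,y^{(N)}]\supseteq S^{(N)},\qquad
\frc_m=\prod_i\iota_i(\frn_m)S^{(N)},\qquad
h=\pi^{\lceil Na\rceil}\prod_i\iota_i(g).
\]
The ring $T$ is a localization of a smooth $k$-algebra. We claim that every divisorial valuation $u$ on $T$ satisfies
\begin{equation}\label{onT}
A_T(u)+u(h)\geq\mu\,u(\frc_\bullet).
\end{equation}
If $u(\pi)=0$, then $u(z)=0$ and the right side vanishes. Otherwise we may assume that $u(\pi)=1$. Then $u|_\cO=w$, and hence $w_i:=u\circ\iota_i$ lies in $\cW$.

Choose $n+1$ elements of $S\subseteq\cO$ with algebraically independent initial forms for $w$. For each $i$, choose a family $f^{(i)}$ of $n-j$ elements of $S$ whose initial forms give a transcendence basis of $L_{w_i}$ over $L_{w_i|S_j}$. Lemma~\ref{jac}(ii) gives
\[
A'(w_i)=\sum_lw_i(f^{(i)}_l)-w_i\bigl(\det(\partial f^{(i)}/\partial y)\bigr).
\]
Apply Lemma~\ref{jac}(i), on the polynomial ring $S[y^{(1)},\dots,y^{(N)}]$, to the first $n+1$ elements together with all the $\iota_i(f^{(i)})$. The Jacobian matrix is block triangular, so the log discrepancy of $u$ on this ring is at least $A(w)+\sum_iA'(w_i)$. That log discrepancy equals $A_T(u)+A(w)-1$. Therefore $A_T(u)\geq\sum_iA'(w_i)$, and \eqref{onT} follows by summing the hypothesis over $w_1,\dots,w_N$.

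Let $0<\mu'<\mu$. By (M1) and (M3), we have $h\in\cJ(\frc_\bullet^{\mu'})T$, where the multiplier ideal is computed in $S^{(N)}$. The $\cO$-algebra map $T\to\cO$ sending each $y^{(i)}$ to $y$ extends $\Delta$, and it sends $h$ to $\pi^{\lceil Na\rceil}g^N$. Hence there is $f\in\cJ(\frc_\bullet^{\mu'})$ with $w(\Delta f)\leq\lceil Na\rceil+Nw(g)$. Since $\tilde\nu(\frc_\bullet)=N$, Lemma~\ref{diagonal} and (M2) give
\[
\lceil Na\rceil+Nw(g)\geq\varphi(w)\,\nu(\Delta f)\geq\varphi(w)\,\tilde\nu(f)
\geq\varphi(w)\bigl(N\mu'-N\rho-A(\nu|_{S_j})\bigr).
\]
We divide by $N$, let $N\to\infty$, and then let $\mu'\to\mu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{projection}]
We prove the inequality for $j<n$ and a given valuation $w_0$. If $w_0(z)=0$, then $\varphi(w_0)=0$ and there is nothing to show. Otherwise define $\cW$ as above, and put
\[
a=a_j(w_0),\qquad\theta=\inf_{w\in\cW}\bigl(w(q)-\lambda_j\varphi(w)\bigr).
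\]
The number $\theta$ is finite, as $\varphi(w)\leq w(z)=w_0(z)$ on $\cW$. It suffices to show that $a+\theta\geq0$, and for this we may assume $\theta<0$. For $w\in\cW$, the case $j=n$ and the definition of $\theta$ give
\[
A'(w)+a+w(q)\geq(\lambda_j+\rho)\varphi(w),\qquad w(q)-\theta\geq\lambda_j\varphi(w).
\]
Adding $b-1$ times the second inequality to the first, we get the hypothesis of Lemma~\ref{viehweg} for $g=q_0$, the constant $a-(b-1)\theta\geq0$, and $\mu=b\lambda_j+\rho$. Hence
\[
b\bigl(w(q)-\lambda_j\varphi(w)\bigr)+a-(b-1)\theta\geq0\qquad\text{for all }w\in\cW.
\]
Taking the infimum over $\cW$ yields $a+\theta\geq0$.
\end{proof}

\section{Divisorial valuations}\label{S3}

We keep the notation of \S\ref{S2}. Given $m\geq1$, choose a smooth projective variety $E$ with function field $L$ on which $G_{\leq m}$ generates an invertible subsheaf $\cO_E(M)$ of $L$. The divisor $M$ is nef. We say that $v$ satisfies $(\mathrm S_\tau)$ if, for some $m$,
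\[
M\cdot C\geq\frac m\tau\,\mult_xC
\]
for all $x$ in a dense open subset of $E(\bar k)$ and all irreducible curves $C\subseteq E_{\bar k}$ through $x$. This does not depend on the choice of $E$.

If $G_{\leq m}$ separates $s$-jets, then $M\cdot C\geq s\mult_xC$ for general $x$; see the proof of \cite[Theorem 5.1.17]{Laz}. Hence $(\mathrm S_\tau)$ holds for every $\tau>1/\eps(v)$.

\subsection{Curves through a general point}
We first approximate $\varphi$ by a single ideal, with no error at $\nu$. The argument is Siu's uniform global generation; see \cite[\S9.4]{Laz}.

\begin{lemma}\label{approx}
There is a nonzero $h\in S$ with the following property. For every integer $N\geq1$ there is an ideal $\frb\subseteq S$ such that
\[
w(\frb)\leq N\varphi(w)+w(h)
\]
for all divisorial valuations $w$ on $S$, with equality for $w=\nu$.
\end{lemma}

\begin{proof}
Let $Z\to\Spec S$ be projective and birational, with $Z$ smooth and the center of $\nu$ on $Z$ a divisor. Let $B$ be a relatively very ample divisor, and put $J=\cJ((\frn_\bullet\cO_Z)^N)$. By relative vanishing and Castelnuovo--Mumford regularity, both $\cO_Z(K_Z+(n+2)B)$ and its tensor product with $J$ are globally generated. Since $Z\to\Spec S$ is birational, we can write $K_Z+(n+2)B\sim-H$ with $H$ effective.

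Choose $h\in H^0(Z,\cO_Z(-H))\subseteq S$ with $\nu(h)=\nu(H)$, and let $\frb=H^0(Z,J(-H))$. Then $w(\frb)=w(J)+w(H)$, and the inequality follows from (M2). Since $A_Z(\nu)=1$, (M2) also gives $N-1<\nu(J)\leq N$, so equality holds at $\nu$.
\end{proof}

\begin{proposition}\label{curves}
If $v$ is $q$-minimal for a formal root $q=q_0^{1/b}$, then $v$ satisfies $(\mathrm S_\tau)$ for every $\tau>A(v)+v(q)$.
\end{proposition}

\begin{proof}
\emph{Step 1: key polynomials.}
Let $L_j\subseteq L$ be the field generated by the initial forms of the elements of $k[x_1,\dots,x_j]$. It has transcendence degree $j$ by \eqref{abh}. Among the $p\in k[x_1,\dots,x_j]$ with $\bar p$ transcendental over $L_{j-1}$, choose $p_j$ of minimal value, and put $p_j'=\partial p_j/\partial x_j\neq0$. If $z,p_1,\dots,p_j$ have algebraically independent initial forms for a valuation $w$ on $S$, then Lemma~\ref{jac}(ii) gives
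\begin{equation}\label{key}
a_j(w)=\sum_{i\leq j}\bigl(w(p_i)-w(p_i')\bigr).
\end{equation}
This applies to $\nu$, so $v(p_j)-v(p_j')=a_j(\nu)-a_{j-1}(\nu)>0$. By the minimality of $v(p_j)$, the element $\bar p_j'$ is algebraic over $L_{j-1}$.

\emph{Step 2: poles of $G_{\leq m}$.}
Let $N$ be a positive common multiple of the integers $b\lambda_1,\dots,b\lambda_n$. Take $h$ and $\frb$ as in Lemma~\ref{approx}, and put
\[
m=N+\nu(h),\qquad g_j=\bar h\,\bar q_0^{\,N/(b\lambda_j)}.
\]
Since $v(q)\leq\lambda_j$, we have $g_j\in G_{\leq m}$. We claim that every divisorial valuation $u$ of $L$ that is trivial on $L_{j-1}$ satisfies
\begin{equation}\label{poles}
\min_{f\in G_{\leq m}}u(f)\leq u(g_j)+\frac N{\lambda_j}\min\{0,u(\bar p_j)\}.
\end{equation}
This is clear if $u(\bar p_j)\geq0$, so suppose that $u(\bar p_j)<0$.

Choose generators $f_1,\dots,f_r$ of $\frb$ with $\nu(f_l)=m$ for all $l$. Let $\Sigma$ consist of $z$, $h$, $q_0$ and all the $f_l$, $p_i$, $p_i'$. Take a smooth projective birational model $Z$ of $\Spec S$ on which the center of $\nu$ is a divisor $E'$. Then $E'$ is a projective variety with function field $L$. After blowing up, we may assume that the center of $u$ on $E'$ is a prime divisor $P\subset E'$, and that the union of the divisors of the elements of $\Sigma$ has simple normal crossings. We rescale $u$ to have value group $\ZZ$.

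There are coordinates $y_1,y_2$ in the two-dimensional local ring $\cO_{Z,P}$ such that $y_1$ defines $E'$ and every $f\in\Sigma$ is a unit times a monomial in $y_1,y_2$. Then $f/z^{\nu(f)}$ is a unit times $y_2^{u(\bar f)}$. The order valuation $w$ of $\cO_{Z,P}$ therefore satisfies
\begin{equation}\label{linear}
w(f)=\nu(f)w(z)+u(\bar f)\qquad\text{for }f\in\Sigma.
\end{equation}
Its graded ring is a polynomial ring $k(P)[Y_1,Y_2]$. For $i<j$, the functions $p_i/z^{v(p_i)}$ are units, and their residues in $k(P)$ are algebraically independent because $u$ is trivial on $L_{j-1}$. Up to factors in $k(P)^*$, the initial form of $p_j/z^{v(p_j)}$ is a nonzero power of $Y_2$, and that of $z$ is $Y_1$ times a power of $Y_2$. Thus \eqref{key} applies to $w$.

Now $u$ vanishes on nonzero elements algebraic over $L_{j-1}$, in particular on $\bar p_1,\dots,\bar p_{j-1}$ and $\bar p_1',\dots,\bar p_j'$. By \eqref{key}, \eqref{linear} and Proposition~\ref{projection},
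\[
\lambda_j\varphi(w)\leq a_j(w)+w(q)=\lambda_jw(z)+u(\bar p_j)+u(\bar q_0)/b.
\]
It follows that
\[
m\,w(z)+\min_lu(\bar f_l)=w(\frb)\leq N\varphi(w)+w(h)\leq m\,w(z)+u(g_j)+\frac N{\lambda_j}u(\bar p_j).
\]
Since each $\bar f_l$ lies in $G_{\leq m}$, this proves \eqref{poles}.

\emph{Step 3: degrees of curves.}
Choose $E$ and $M$ for this $m$, in such a way that every $\bar p_j$ defines a morphism $E\to\PP^1$. Let $F_j$ be the divisor of poles of $\bar p_j$, and let $\psi_j=(\bar p_1,\dots,\bar p_j)\colon E\to(\PP^1)^j$. If a prime divisor $P\subset E$ dominates the target of $\psi_{j-1}$, then $\ord_P$ is trivial on $L_{j-1}$. By \eqref{poles}, such a divisor has nonnegative coefficient in
\[
D_j:=M+\dv(g_j)-\frac N{\lambda_j}F_j.
\]
Let $x\in E(\bar k)$ be general. Then $\psi_n$ is \'etale at $x$, the point $x$ lies on no $D_j$, and for each $j$ the fiber of $\psi_{j-1}$ through $x$ misses the negative part of $D_j$.

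Given an irreducible curve $C$ through $x$, let $j$ be the least index for which $\bar p_j|_C$ is nonconstant. Then $C$ lies in a fiber of $\psi_{j-1}$, so $D_j\cdot C\geq0$. Moreover, $F_j$ is linearly equivalent to the fiber of $\bar p_j$ through $x$, so $F_j\cdot C\geq\mult_xC$. Therefore
\[
M\cdot C\geq\frac N{\lambda_j}\mult_xC\geq\frac N{A(v)+v(q)}\mult_xC.
\]
As $h$ does not depend on $N$, the ratio $N/m$ tends to $1$ when $N\to\infty$.
\end{proof}

\subsection{Lifting adjoint sections}
We now combine Demailly's argument for separating jets \cite{Dem} with the lifting of sections from $E$.

\begin{proposition}\label{adjoint}
If $v$ satisfies $(\mathrm S_\tau)$, then:
\begin{enumerate}
\item[(i)] $G_{\leq(n+s)\tau-A(v)}$ separates $s$-jets for every $s\geq0$;
\item[(ii)] $G_{\leq2n\tau-A(v)}$ generates $L$;
\item[(iii)] $v$ is $q$-minimal for some $q\in R$ with $A(v)+v(q)\leq n\tau$.
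\end{enumerate}
\end{proposition}

\begin{proof}
Let $m$ be as in $(\mathrm S_\tau)$. Take a log resolution $Z\to\Spec S$ of $z\cdot\frn_m$ on which the center of $\nu$ is a divisor $E$, and write $\frn_m\cO_Z=\cO_Z(-F)$. The divisor $m\dv(z)-F$ does not involve $E$, and its restriction to $E$ is $M$.

Given an integer $c\geq1$, put
\[
N=\lfloor c\tau\rfloor+1,\qquad N'=\lfloor c\tau\rfloor-A(v),\qquad
B=K_{Z/\Spec S}-\Bigl\lfloor\frac NmF\Bigr\rfloor,\qquad D=\frac NmM.
\]
By adjunction and the normal crossing condition, $(B+E)|_E\sim K_E+\lceil D\rceil$. Relative vanishing gives $H^1(Z,B)=0$, so the restriction map
\[
H^0(Z,B+E)\longrightarrow H^0(E,K_E+\lceil D\rceil)
\]
is surjective. The positive part of $B+E$ is exceptional, and the coefficient of $E$ in $B+E$ is $-N'$. Hence the source consists of elements $f\in S$ with $\nu(f)\geq N'$. Trivializing by $z^{N'}$ at the generic point of $E$, we identify the target with a subspace of $G_{\leq N'}$.

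Let $\sigma$ be the blowup of $E_{\bar k}$ at a general point $x$, with exceptional divisor $e$. By $(\mathrm S_\tau)$, the divisor $\sigma^*D-(N/\tau)e$ is nef. In particular $D$ is big on every component of $E_{\bar k}$. Since $N/\tau>c$, the divisor $\sigma^*D-ce$ is nef and big.

For $c=n+s$, the vanishing theorem gives $H^1(\sigma^*(K_E+\lceil D\rceil)-(s+1)e)=0$. Thus $K_E+\lceil D\rceil$ separates $s$-jets at $x$, which proves (i).

For $c=2n$, blow up any two distinct points of a suitable dense open subset, with exceptional divisors $e$ and $e'$. By averaging, the pullback of $D$ minus $ne+ne'$ is nef and big. The vanishing theorem shows that $K_E+\lceil D\rceil$ separates the two points. It therefore defines a birational map, which proves (ii).

For $c=n$, we obtain $f\in H^0(Z,B+E)$ with $\nu(f)=N'$. Let $\Theta$ be the reduced simple normal crossing divisor of the resolution. The coefficient of $E$ in $\frac NmF$ is an integer, so $\dv(f)+K_{Z/\Spec S}+\Theta\geq\frac NmF$. Consequently, every valuation $\tilde w$ on $S$ satisfies
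\begin{equation}\label{lifted}
A(\tilde w)+\tilde w(f)\geq\frac Nm\tilde w(\frn_m)\geq N\varphi(\tilde w).
\end{equation}
Write $f=\sum f_iz^i$, choose $i$ with $v(f_i)+i=N'$, and put $q=f_i$. Then $A(v)+v(q)=N-1-i\leq n\tau$. Let $w$ be a divisorial valuation on $R$, and put $\gamma=\varphi_v(w)$. Extend $w$ to $S$ by $\tilde w(\sum g_lz^l)=\min_l(w(g_l)+l\gamma)$. We have $A(\tilde w)=A(w)+\gamma$ by Lemma~\ref{jac}(ii), while $\varphi(\tilde w)=\gamma$ and $\tilde w(f)\leq w(q)+i\gamma$. Thus \eqref{lifted} gives \eqref{minimal} for $w$, and (iii) follows from (M1).
\end{proof}

\begin{corollary}\label{divisorial}
Let $v$ be any divisorial valuation centered at the origin.
\begin{enumerate}
\item[(i)] Theorem~B holds for $v$, and $v$ is $q$-minimal for some $q\in R$ with $A(v)+v(q)\leq n/\eps(v)$.
\item[(ii)] If $v$ is $q$-minimal for a formal root $q$, then $1/\eps(v)\leq A(v)+v(q)$.
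\end{enumerate}
\end{corollary}

\begin{proof}
The statements are invariant under rescaling, so we may assume that the value group is $\ZZ$. For (i), apply Proposition~\ref{adjoint} with $\tau$ slightly larger than $1/\eps(v)$. For (ii), Propositions~\ref{curves} and~\ref{adjoint}(i) give $\eps(v)\geq s/((n+s)\tau)$ for all $s$ and all $\tau>A(v)+v(q)$.
\end{proof}

\section{Arbitrary valuations}\label{S4}

\subsection{Proof of Theorem B and of the upper bound in Theorem A}
The upper bound is trivial when $\eps(v)=0$, so let $v$ be quasi-monomial. By \cite[Lemma 3.6]{JM}, it is monomial in coordinates $y_1,\dots,y_r$ at a point $\eta$ of a smooth model $Y$, with positive and rationally independent weights $\alpha$. Let $v_\beta$ be the monomial valuation with positive rational weights $\beta$. As $\beta\to\alpha$, we have $A(v_\beta)\to A(v)$ and
\begin{equation}\label{close}
(1-\delta)v\leq v_\beta\leq(1+\delta)v,\qquad\text{where }\delta=\delta(\beta)\to0.
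\end{equation}
For all these valuations, the graded ring of $\cO_{Y,\eta}$ is the polynomial ring $k(\eta)[Y_1,\dots,Y_r]$. We use this to identify $L_{v_\beta}$ with $L_v$.

Fix $t_0>0$, and choose $e_1,\dots,e_l\in R$ whose initial forms are a basis of $G^v_{\leq2t_0}$. These forms are monomials with coefficients in $k(\eta)$, so they are also the initial forms for $v_\beta$ when $\beta$ is near $\alpha$. The ring $R$ is the direct sum of the span of the $e_i$ and of the ideal $\{v>2t_0\}$, and $v_\beta>t_0$ on the latter. Hence, for $t\leq t_0$ and $\beta$ near $\alpha$, the space $G^{v_\beta}_{\leq t}$ is spanned by the $\bar e_i$ with $v_\beta(e_i)\leq t$.

As $t_0$ is arbitrary, this implies $\liminf_{\beta\to\alpha}\eps(v_\beta)\geq\eps(v)$. It also implies that $G^{v_\beta}_{\leq t_\beta}\subseteq G^v_{\leq t}$ for $\beta$ near $\alpha$, whenever $\limsup t_\beta\leq t$. Theorem~B now follows from Corollary~\ref{divisorial}(i).

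The same corollary gives $q_\beta\in R$ such that $v_\beta$ is $q_\beta$-minimal and
\[
\mu_\beta:=A(v_\beta)+v_\beta(q_\beta)\leq n/\eps(v_\beta).
\]
The values $v(q_\beta)$ are bounded, so they are constant along some sequence $\beta\to\alpha$. Along this sequence, $\mu_\beta$ tends to $\mu:=A(v)+v(q_\beta)$, and $\mu\leq n/\eps(v)$. By \eqref{close} and (M1),
\[
\lct^{(q_\beta)}(\fra_\bullet(v))\geq\mu_\beta/(1+\delta).
\]
The ideals $\cJ(\fra_\bullet(v)^{\mu'})$ with $\mu'<\mu$ contain $\fra_{\lceil\mu\rceil}(v)$, which has finite codimension. They are therefore constant for $\mu'$ close to $\mu$, and $q_\beta$ belongs to all of them when $\beta$ is close to $\alpha$. By (M1), $v$ is $q_\beta$-minimal, so $\lambda(v)\leq n/\eps(v)$.\qed

\subsection{Approximation by minimal divisorial valuations}
Suppose now that $A(v)<\infty$ and that $v$ is $q$-minimal, with $q\in R$. Put $\lambda=A(v)+v(q)$. We do not assume that $v$ is quasi-monomial. The next lemma is the reason for allowing formal roots.

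\begin{lemma}\label{net}
Given a nonzero $g\in R$ and $\delta>0$, there is a divisorial valuation $w\geq v/2$ such that
\[
A(w)<A(v)+\delta,\qquad1/\eps(w)<\lambda+\delta,
\]
and $|w(f)-v(f)|<\delta$ for every $f\in R$ dividing $g$.
\end{lemma}

\begin{proof}
Choose $b$ with $v(g)/b<\delta$, and put $q'=(q^bg)^{1/b}$ and $\fra_\bullet=\fra_\bullet(v)$. On a log resolution of $qg\cdot\fra_m$ we find, as in \cite[Lemma 6.7]{JM}, a divisorial valuation $w_m$ that minimizes $(A(w)+w(q'))/w(\fra_m)$ among all valuations $w$. Normalize it by $w_m(\fra_m)=m$. It is centered at the origin, and it is $q'$-minimal because $w(\fra_m)\geq m\,\varphi_{w_m}(w)$ for all $w$. Comparison with $v$ gives
\begin{equation}\label{compare}
A(w_m)+w_m(q)+w_m(g)/b\leq\lambda+v(g)/b.
\end{equation}
Hence $1/\eps(w_m)<\lambda+\delta$ by Corollary~\ref{divisorial}(ii).

As in \cite{ELS}, (M2) gives $\cJ(\fra_\bullet^{m+A(v)})\subseteq\fra_m$, and then $m\leq(m+A(v))\varphi_v(w_m)$. Put $c_m=m/(m+A(v))$. Using \eqref{minimal}, we obtain
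\[
w_m\geq c_mv,\qquad A(w_m)+w_m(q)\geq c_m\lambda.
\]
Since $c_m\to1$, these inequalities and \eqref{compare} imply that $\limsup A(w_m)\leq A(v)$ and $\limsup w_m(g)\leq v(g)$. As $\liminf w_m(f)\geq v(f)$ for all $f\in R$, it follows that $w_m(f)\to v(f)$ whenever $f$ divides $g$. Up to scalars there are finitely many such $f$, so we may take $w=w_m$ with $m\gg0$.
\end{proof}

\subsection{Proof of the lower bound in Theorem A}
We keep the assumptions of the previous subsection and prove that $\eps(v)\geq1/\lambda$. It suffices to show that $G^v_{\leq(n+s)\lambda}$ separates $s$-jets for every $s\geq1$.

Let $\mathcal I$ be the set of pairs $i=(g,\delta)$ with $0\neq g\in R$ and $0<\delta<1$. It is directed by divisibility of $g$ and by decreasing $\delta$. Fix an ultrafilter on $\mathcal I$ containing all the sets $\{i\mid i\geq i_0\}$. Limits below are taken along it. For each $i$, choose $w_i$ as in Lemma~\ref{net}.

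By Corollary~\ref{divisorial}(i), there is a family $f_i=(f_{i,l})$ of $\binom{n+s}{n}$ polynomials, with $w_i(f_{i,l})\leq(n+s)(\lambda+\delta)$, whose initial forms for $w_i$ separate $s$-jets. Since $w_i\geq v/2$, we may discard terms of high order and assume that the degrees of the $f_{i,l}$ are bounded independently of $i$. Lemma~\ref{jac}(iii) gives
\begin{equation}\label{wronskian}
\kappa A(w_i)=\sum_lw_i(f_{i,l})-w_i(W_s(f_i)).
\end{equation}

Let $k^\sharp$ be the ultrapower of $k$. A polynomial $h\in k^\sharp[x]$ is represented by a family $(h_i)$ in $R$ of bounded degree, and we put $w^\sharp(h)=\lim w_i(h_i)$. This is finite for $h\neq0$, because $w_i(h_i)\leq A(w_i)\deg h_i$ when $h_i\neq0$ \cite[Proposition 5.10]{JM}. Thus $w^\sharp$ is a valuation on $k^\sharp[x]$, centered at the origin, and it extends $v$. Two applications of Lemma~\ref{jac}(i), together with Lemma~\ref{net}, give
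\[
A(v)\leq A(w^\sharp)\leq\lim A(w_i)\leq A(v).
\]
We may therefore pass to the limit in \eqref{wronskian}. By Lemma~\ref{jac}(iii), the space $G^{w^\sharp}_{\leq(n+s)\lambda}$ separates $s$-jets over $k^\sharp$. Separation of jets is a rank condition, so it remains to prove that the natural map
\begin{equation}\label{basechange}
G^v\otimes_kk^\sharp\longrightarrow G^{w^\sharp}
\end{equation}
is an isomorphism.

Choose $n$ elements of $k^\sharp[x]$ whose initial forms are algebraically independent over $k^\sharp$. Their coefficients generate a field $k_1$, of some finite transcendence degree $d$ over $k$. The restriction $w_1$ of $w^\sharp$ to $k_1(x)$ satisfies $\trdeg_kL_{w_1}\geq n+d$. Hence $\trdeg_kL_v=n$ by \eqref{abh}, and we can choose $y_1,\dots,y_n\in R$ with algebraically independent initial forms for $v$. Then $A_y(w^\sharp)=A(v)=A(w^\sharp)$. By Lemma~\ref{jac}(ii), the map \eqref{basechange} is injective on the subring $k^\sharp[\bar y_1,\dots,\bar y_n]$.

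The field $k$ has characteristic zero and is algebraically closed in its ultrapower, so $G^v\otimes_kk^\sharp$ is a domain. It is algebraic over the above subring, and hence \eqref{basechange} is injective. Finally, every element of $k^\sharp[x]$ is a $k^\sharp$-linear combination of elements of $R$ whose initial forms are linearly independent over $k$. By injectivity there is no cancellation among these forms, so \eqref{basechange} is also surjective.\qed

\subsection{Proof of Corollary C}
The normalization gives $\lambda=A(v)+v(\frq)$, so $1/\eps(v)\leq\lambda$ by Theorem~A. Assertions (i) and (ii) follow from Theorem~B, with $s=1$ for (i).

For (iii), let $v_0=r_{Y,D}(v)$. By \cite[Corollary 4.8]{JM}, we have $v_0\leq v$, with equality on the ideals in the statement. By (i), these include the ideal of $\overline{\{\xi\}}$, so $v_0$ has center $\xi$. Transfer both valuations to $R$ as in \S\ref{reduction}, and choose $f=(f_1,\dots,f_n)$ in $R$ as in (i). Then $v_0(f_i)=v(f_i)$ and $v_0(\Jac(f))\leq v(\Jac(f))$. Lemma~\ref{jac} gives
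\[
A(v_0)\geq A_f(v_0)\geq A_f(v)=A(v),
\]
and therefore $v\in\QM(Y,D)$ by \cite[Corollary 5.4]{JM}.\qed

\section{The monomial case}\label{S5}

We finish the proof of Theorem~A by showing that its constants are optimal. Let $v$ be the monomial valuation on $R$ with weights $0<\alpha_1\leq\dots\leq\alpha_n$. For every $w$ we have
\[
A(w)\geq\sum_iw(x_i)\geq\varphi_v(w)\sum_i\alpha_i.
\]
Thus $v$ computes the log canonical threshold of $\fra_\bullet(v)$, and $\lambda(v)=A(v)=\sum_i\alpha_i$.

The space $G_{\leq t}$ consists of the polynomials of weighted degree at most $t$. If $t\geq s\alpha_n$, it contains all polynomials of degree at most $s$, so it separates $s$-jets. If $t<s\alpha_n$, it is annihilated by $(\partial/\partial x_n)^s$, so it does not. Hence $\eps(v)=1/\alpha_n$ and
\[
\eps(v)\lambda(v)=\frac{\alpha_1+\dots+\alpha_n}{\alpha_n}.
\]
This equals $1$ when $n=1$, and it takes every value in $(1,n]$ when $n\geq2$. Neither constant in Theorem~A can therefore be improved, even for valuations computing log canonical thresholds. When all the weights equal $1$, we have $(n+s)/\eps(v)-A(v)=s$, so the bound for jets in Theorem~B is sharp as well.

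\end{document}
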